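\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\irk}{irk}
\DeclareMathOperator{\Sol}{Sol}

\begin{document}

\title{\textbf{Exponential lower bounds for circuits of span programs \\ and the power of secret sharing over rings}}
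\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study monotone circuits whose gates are span programs over fields or finite rings, where the ring may change from gate to gate and size is measured by the length of modules. We prove an exponential lower bound for such circuits computing an explicit function in $\mathsf{P}$. Then we construct an access structure on $N$ parties that has a secret sharing scheme over $\Z/2^k\Z$ with shares of $O(\log N)$ bits, but requires circuits of size $2^{N^{\Omega(1)}}$ if the gates are over fields. In particular, abelian secret sharing schemes can be exponentially more efficient than mixed-linear ones. This answers a question of Jafari and Khazaei.
\end{abstract}

\section*{Introduction and motivation}

In a secret sharing scheme a dealer distributes shares of a secret to $N$ parties. Certain sets of parties, which form the access structure, can recover the secret, and all other sets learn nothing about it. Most known schemes are linear over a finite field, and these correspond to the monotone span programs of \cite{KW}.

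The choice of the field matters \cite{BW,PR}, so there is something to gain from using several fields at once. This can be done in parallel, as in the \emph{mixed-linear} schemes of Jafari and Khazaei \cite{JK}, or by composition, as in the \emph{quasi-linear} schemes of Beimel and Ishai \cite{BI}. One can also replace vector spaces by arbitrary finite abelian groups. It is shown in \cite{JK} that mixed-linear schemes beat schemes over a single field by a constant factor, and it is left open whether abelian schemes beat mixed-linear ones. The recent paper \cite{Kh} separates the entropy cones of abelian and of homomorphic schemes. It points out that this does not yet give an access structure for which even homomorphic schemes, a larger class, beat mixed-linear ones.

All these ways of combining linear schemes are special cases of one model of computation: a monotone circuit in which each gate is a span program over a ring of its own. We call it a \emph{span circuit}. Exponential lower bounds are known for monotone circuits with AND and OR gates (see e.g.\ \cite{GGKS}) and for a single span program over a field \cite{PR,dR}. However, each of these two models can be exponentially stronger than the other \cite{GKRS,PR}, so neither kind of bound applies to their combination. We know of no earlier superpolynomial lower bound for span circuits computing an explicit function, even if all gates are over $\F_2$.

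In this paper we prove such bounds. We start from the idea of Gorla and Ravagnani \cite{GR} that, over a principal ideal ring, the length $\lambda$ of a module should take the place of dimension. They measure the information that is lost in passing from a module $M$ to a module $M'$ by $\lambda(M/(M\cap M'))$. We define a gate as a family of submodules in which every set of inputs loses either all or nothing of a target module, and we measure its cost by length. The rank method for span programs then extends to rings, and a robust form of it can be applied to one gate of a circuit after another. We obtain two results.
\begin{itemize}
\item There is an explicit monotone function in $\mathsf{P}$, with $N$ inputs, for which every span circuit has size $2^{\Omega(N^{1/38})}$. Each gate may be over any field or any finite commutative ring (Theorem~\ref{allrings}).
\item There is an explicit access structure on $N$ parties with a scheme over $\Z/2^k\Z$ that shares one bit using $O(\log N)$ bits per party, but for which every span circuit with gates over fields has size $2^{\Omega(N^{1/125})}$ (Theorem~\ref{separation}). The same lower bound holds for the information ratio of mixed-linear schemes, with secrets of any size, and for the share size of compositions of linear schemes (Corollary~\ref{sharing}).
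\end{itemize}
We have not tried to optimize the exponents.

Several ingredients come from earlier work. The rank method is due to Razborov \cite{Ra} and G\'al \cite{Gal}, and was extended to multi-linear schemes in \cite{BBPT}. Pitassi and Robere \cite{PR} obtain the matrices for this method from Nullstellensatz designs. Discarding a few inputs at each gate and passing to a spread subfamily follows \cite{GGKS,LMMPZ}, and standard monomials were used for circuit lower bounds by Smolensky \cite{Sm}. Our consistency condition is close to the cohomological consistency of \cite{OC}; see also \cite{CGP}. The design in Lemma~\ref{matchings} is essentially that of Beame and Riis \cite{BR}. That equations modulo growing powers of two can defeat linear algebra over fields was discovered, in the setting of finite model theory, in \cite{Li,DGL}. The main new step is Theorem~\ref{lifting}, which joins the rank method to the gate-by-gate method by means of Lemmas~\ref{gate} and~\ref{robust}.

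The paper is organized as follows. In Section~\ref{secprel} we define span circuits and prove a length inequality for one gate. In Section~\ref{secbound} we derive a lower bound for circuits from a consistency property of a system of equations. In Section~\ref{secconstr} we construct two systems with this property, and Section~\ref{secsep} contains the main results.

\section{Algebraic preliminaries}\label{secprel}

Throughout the paper $R$ is a commutative Artinian ring, for instance a field or a finite principal ideal ring, and all $R$-modules have finite length. Length is monotone, additive on direct sums, and does not increase under homomorphic images. We write $[t]=\{1,\ldots,t\}$.

By a \textbf{base ring} we mean $\Q$ or $\Z/p^k\Z$ with $p$ prime. The ring $R$ is a finite product of local rings, and each of these contains a unique base ring. Let $H$ be a matrix over a base ring $\Lambda$. We denote by $\rk(H)$ its rank over the residue field of $\Lambda$. We denote by $\irk(H)$ its \textbf{inner rank}, the least $r$ such that $H$ factors through $\Lambda^r$. Inner rank is subadditive for sums and for decompositions into blocks. It does not increase in passing to a submatrix, and it is at most the number of distinct rows.

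\subsection{Span gates and span circuits}

\begin{definition}\label{defgate}
A \textbf{span gate} over $R$ with $t$ inputs consists of an $R$-module $M$ and submodules $M_0\neq 0$ and $M_1,\ldots,M_t$ with the following property. For $A\subseteq[t]$ let $M_A=\sum_{i\in A}M_i$. Then either $M_0\subseteq M_A$, and $A$ is \textbf{accepted}, or $M_0\cap M_A=0$, and $A$ is \textbf{rejected}. We require that $[t]$ is accepted. The \textbf{cost} of the gate is
$$\frac{\lambda(M_1)+\ldots+\lambda(M_t)}{\lambda(M_0)}\ \ge\ 1.$$
A \textbf{span circuit} is an acyclic Boolean circuit of span gates, possibly over different rings. A gate outputs $1$ if it accepts the set of its inputs that are equal to $1$. The \textbf{size} of the circuit is the sum of the costs of its gates.
\end{definition}

\begin{examples}\label{exgates}
The following are span gates.
\begin{itemize}
\item A monotone span program over a field, with target line $M_0$. Its cost is at most the number of its rows. In particular, binary AND and OR gates have cost $2$ over every field.
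\item An \textbf{abelian} secret sharing scheme. Here the dealer picks a uniform element $g$ of a finite abelian group $G$. The secret and the shares are $\varphi_0(g)$ and $\varphi_1(g),\ldots,\varphi_t(g)$, for surjective homomorphisms $\varphi_i:G\to G_i$. Let $M$ be the character group of $G$, and let $M_i$ consist of the characters that are trivial on $\ker\varphi_i$. Then $|M_i|=|G_i|$. The shares in $A$ determine the secret if and only if $M_0\subseteq M_A$, and they are independent of it if and only if $M_0\cap M_A=0$.
\end{itemize}
The total \textbf{information ratio} of an abelian scheme is $\sum_{i\ge1}\log|G_i|/\log|G_0|$. A scheme is \textbf{mixed-linear} if it is a direct product of linear schemes over finite fields, with secrets of any dimension. In this case $G$ has squarefree exponent.
\end{examples}

\begin{remark}\label{local}
A gate over $R$ is the direct sum of its components over the local factors of $R$. Every component with nonzero target accepts the same sets as the gate, and one of these components costs no more than the gate. Hence we may assume that each gate is over a local ring, whose base ring we call the \textbf{base ring of the gate}. In the same way, an abelian scheme has a $p$-primary component whose cost is at most the total information ratio of the scheme.
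\end{remark}

\subsection{A length inequality}

\begin{lemma}\label{gate}
Consider a span gate with base ring $\Lambda$. Let $(A_x)_{x\in X}$ be a finite family of accepted sets and $(B_y)_{y\in Y}$ a finite family of rejected sets. Let $X_i=\{x: i\in A_x\}$ and $Y_i=\{y: i\notin B_y\}$. Then every $H\in\Lambda^{X\times Y}$ satisfies
$$\rk(H)\,\lambda(M_0)\le\sum_{i=1}^t\irk(H|_{X_i\times Y_i})\,\lambda(M_i).$$
\end{lemma}

\begin{proof}
Define
$$\Theta:M^X\to\bigoplus_{y\in Y}M/M_{B_y},\qquad (v_x)_x\mapsto\Big(\sum_xH_{xy}v_x+M_{B_y}\Big)_y.$$
Since $M_0$ embeds in each $M/M_{B_y}$, the module $\Theta(M_0^X)$ is isomorphic to the image of $H:M_0^X\to M_0^Y$. The matrix $H$ has an invertible square submatrix of order $\rk(H)$. Therefore $\lambda(\Theta(M_0^X))\ge\rk(H)\lambda(M_0)$.

Since each $A_x$ is accepted, we have $M_0^X\subseteq\sum_iM_i^{X_i}$, where $M_i^{X_i}$ is extended by zero outside $X_i$. If $y\notin Y_i$, then $M_i\subseteq M_{B_y}$, so the $y$-component of $\Theta$ vanishes on $M_i^{X_i}$. Hence $\Theta(M_i^{X_i})$ is a quotient of the image of $H|_{X_i\times Y_i}:M_i^{X_i}\to M_i^{Y_i}$. This map factors through $M_i^r$ with $r=\irk(H|_{X_i\times Y_i})$. Summing the lengths over $i$ gives the result.
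\end{proof}

\section{Bounds for span circuits}\label{secbound}

In this section we associate a set of inputs to a system of equations, and show that a consistency property of the system forces span circuits to be large.

Let $\mE$ be a system of linear equations with integer coefficients in $z_1,\ldots,z_n$. A \textbf{partial assignment} is an element $\sigma\in\{0,1\}^I$ with $I\subseteq[n]$. Its size is $|I|$, and $\one_\sigma$ is the function on $\{0,1\}^n$ that indicates agreement with $\sigma$. We identify functions on $\{0,1\}^n$ with multilinear polynomials.

\begin{definition}\label{consistent}
Let $\mR$ be a nonempty set of base rings, and suppose that each equation of $\mE$ has at most $d<n$ variables. We say that $\mE$ is \textbf{$d$-consistent over $\mR$} if the partial assignments of size at most $d$ can be divided into \textbf{safe} and \textbf{unsafe} ones so that the following hold:
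\begin{enumerate}[label={\arabic*)}]
\item The empty assignment is safe. An assignment to the variables of an equation that violates the equation is unsafe.
\item For every $\Lambda\in\mR$ and every safe $\sigma$ there is a $\Lambda$-linear functional $L$ on the functions $\{0,1\}^n\to\Lambda$ such that $L(\one_\sigma)=1$, and $L(\one_\tau w)=0$ for all unsafe $\tau$ and all $w$ of degree at most $2d$.
\end{enumerate}
\end{definition}

The division into safe and unsafe assignments must be the same for all $\Lambda\in\mR$. This is what allows a circuit to change rings.

\begin{notation}
Let $m=n^6$, and introduce variables $y_{ia}$ for $(i,a)\in[n]\times[m]$. A \textbf{selection} is a set $\alpha\subseteq[n]\times[m]$ whose elements have distinct first coordinates. These coordinates form its \textbf{domain}. Let $\mX$ be the set of the $m^n$ selections with domain $[n]$, and let $\mY=\{0,1\}^{[n]\times[m]}$. For $y\in\mY$, let $y_\alpha$ be the partial assignment that gives $z_i$ the value $y_{ia}$ for each $(i,a)\in\alpha$.

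Let $\mE^*$ be the set of pairs $(e,\alpha)$, where $e\in\mE$ and the domain of $\alpha$ is the set of variables of $e$. We regard $(e,\alpha)$ as the equation obtained from $e$ by replacing $z_i$ with $y_{ia}$ for each $(i,a)\in\alpha$. For $x\in\mX$ and $y\in\mY$ let
$$E_x=\{(e,\alpha)\in\mE^*:\alpha\subseteq x\},\qquad E^y=\{(e,\alpha)\in\mE^*: y_\alpha\mbox{ satisfies }e\}.$$
Thus $E_x$ is a copy of $\mE$, while $E^y$ has the solution $y$. We consider circuits whose inputs are indexed by $\mE^*$, and evaluate them on subsets of $\mE^*$.
\end{notation}

\begin{theorem}\label{lifting}
Let $n$ be larger than an absolute constant, and let $\mE$ be $d$-consistent over $\mR$. Consider a span circuit whose gates have base rings in $\mR$, and which accepts every $E_x$ and rejects every $E^y$. Then its size is greater than $n^d$.
\end{theorem}

We need two lemmas. The first one converts the functional of Definition~\ref{consistent} into a polynomial.

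\begin{lemma}\label{dual}
Let $\sigma$ and $L$ be as in Definition~\ref{consistent}, and let $P(z)=(-1)^{z_1+\ldots+z_n}L(\one_z)$ for $z\in\{0,1\}^n$. Denote by $P|_\tau$ the polynomial obtained by substituting a partial assignment $\tau$ into $P$. Then:
\begin{enumerate}[label={\arabic*)}]
\item in $P|_\sigma$, the product of all the remaining variables has coefficient $\pm1$,
\item if $\tau\in\{0,1\}^J$ is unsafe, then every monomial of $P|_\tau$ has degree less than $n-|J|-2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau\in\{0,1\}^J$ be arbitrary and let $T\subseteq[n]\setminus J$. By M\"obius inversion, the coefficient of $\prod_{i\in T}z_i$ in $P|_\tau$ is, up to sign, the sum of $L(\one_z)$ over all $z$ that extend $\tau$ and vanish outside $J\cup T$. This sum equals
$$L\Big(\one_\tau\prod_{i\notin J\cup T}(1-z_i)\Big).$$
Both statements follow.
\end{proof}

The second lemma shows that certain polynomials remain largely independent on any subset of $\mY$ that is not extremely small. The \textbf{density} of $Y\subseteq\mY$ is $|Y|/|\mY|$. Let $\eta=\exp(-n^2/20)$.

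\begin{lemma}\label{robust}
Let $n\ge2$ and $1\le r\le n$. Let $\mB$ be a nonempty family of $r$-subsets of $[n]\times[m]$ such that every nonempty set $\gamma$ is contained in at most $n^{-3|\gamma|}|\mB|$ members of $\mB$. For $B\in\mB$ let $P_B$ be a polynomial over a field $\F$ of the form
$$P_B=\pm\prod_{(i,a)\in B}y_{ia}+(\mbox{terms of degree less than }r).$$
If $Y\subseteq\mY$ has density at least $\eta$, then the restrictions of the $P_B$ to $Y$ span a space of dimension at least $|\mB|/2$.
\end{lemma}

\begin{proof}
Fix a monomial order that refines the degree. A monomial is \emph{standard} if it is not the leading monomial of a polynomial over $\F$ that vanishes on $Y$. The standard monomials are squarefree, are closed under taking divisors, and form a basis of the functions $Y\to\F$. So we may regard them as a family $\mathcal{S}$ of subsets of $[n]\times[m]$ that is closed under taking subsets and has $|\mathcal{S}|=|Y|$. A nontrivial linear combination of the $P_B$ with $B\in\mB\cap\mathcal{S}$ has a standard leading monomial, hence it does not vanish on $Y$. It therefore suffices to show that $\mB'=\mB\setminus\mathcal{S}$ has at most $|\mB|/2$ members.

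Suppose not. Let $U$ be a uniformly random subset of $[n]\times[m]$. Janson's inequality \cite[Theorem 2.14]{JLR} states that $U$ contains no member of $\mB'$ with probability at most $\exp(-\mu^2/(2\Delta))$. Here $\mu=2^{-r}|\mB'|$, and $\Delta$ is the sum of $2^{-|B\cup B'|}$ over the ordered pairs of intersecting members of $\mB'$, equal pairs included. A nonempty set $\gamma$ lies in at most $2n^{-3|\gamma|}|\mB'|$ members of $\mB'$. Grouping the pairs according to $B$ and $\gamma=B\cap B'$, we get
$$\frac{\Delta}{\mu^2}\le\sum_{j\ge1}\binom{n}{j}2^j\cdot2n^{-3j}\le\frac{8}{n^2}.$$
So the probability is at most $\exp(-n^2/16)<\eta$. On the other hand, no member of $\mathcal{S}$ contains a member of $\mB'$, and $U\in\mathcal{S}$ with probability at least $\eta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifting}]
Suppose that the size is at most $n^d$. Then there are at most $n^d$ gates, each of cost at most $n^d$. For a node $v$ of the circuit, let $X_v$ be the set of $x\in\mX$ such that $v$ outputs $1$ on $E_x$. Let $Y_v$ be the set of $y\in\mY$ such that $v$ outputs $0$ on $E^y$.

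We treat the nodes in topological order, and build two growing sets $X^\circ\subseteq\mX$ and $Y^\circ\subseteq\mY$ of discarded elements, which are initially empty. We maintain the following property for every node $v$ already treated:
\begin{equation}\label{invariant}
\begin{array}{c}
\mbox{every $x\in X_v\setminus X^\circ$ contains a selection $\beta$ with $|\beta|\le d$}\\
\mbox{such that $y_\beta$ is unsafe for all $y\in Y_v\setminus Y^\circ$.}
\end{array}
\end{equation}
This property is preserved when $X^\circ$ and $Y^\circ$ grow. It holds for the input node $(e,\alpha)$ with $\beta=\alpha$.

Let $v$ be a gate whose predecessors have been treated, and let $Y'=Y_v\setminus Y^\circ$. Call a selection $\alpha$ with $|\alpha|\le d$ \emph{closed} if, for every safe $\sigma$ on its domain, the set
$$Y'_{\alpha,\sigma}=\{y\in Y':y_\alpha=\sigma\}$$
has density less than $\eta$. Let $X'$ be the set of $x\in X_v\setminus X^\circ$ that contain no closed selection. We claim that
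\begin{equation}\label{claim}
|X'|<m^{n-d/2}.
\end{equation}

Assume that (\ref{claim}) fails. For a set $\alpha$ let $X'_\alpha=\{x\in X':\alpha\subseteq x\}$. Choose $\alpha$ maximal under inclusion such that $|X'_\alpha|\ge m^{-|\alpha|/2}|X'|$, and put $X=X'_\alpha$. Then
$$m^{n-|\alpha|}\ge|X|\ge m^{n-d/2-|\alpha|/2},$$
so $|\alpha|\le d$ and $|X|\ge m^{n-d}$. Since $X$ is nonempty, $\alpha$ is not closed. Hence there is a safe $\sigma$ such that $Y=Y'_{\alpha,\sigma}$ has density at least $\eta$.

Let $\Lambda$ be the base ring of $v$, and let $P$ be the polynomial of Lemma~\ref{dual} for $\Lambda$ and $\sigma$. Define $H\in\Lambda^{X\times Y}$ by $H_{xy}=P(y_x)$. On $Y$, the row $x$ of $H$ is the polynomial $P|_\sigma$ in the variables indexed by $x\setminus\alpha$. By the maximality of $\alpha$ and since $m^{1/2}=n^3$, the family $\{x\setminus\alpha:x\in X\}$ satisfies the hypothesis of Lemma~\ref{robust}. Applying that lemma over the residue field of $\Lambda$, together with Lemma~\ref{dual}, we obtain
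\begin{equation}\label{lower}
\rk(H)\ge\tfrac12|X|\ge\tfrac12n^{-6d}m^n.
\end{equation}

Now let $u$ be a predecessor of $v$, and let $H_u$ be the restriction of $H$ to $(X\cap X_u)\times(Y\cap Y_u)$. No row or column of $H_u$ has been discarded. Split the rows according to a choice of $\beta$ in (\ref{invariant}) for $u$, and for each $\beta$ split the columns according to $\tau=y_\beta$. Every $\tau$ that occurs is unsafe. If $J$ is the domain of $\beta$, the entries of the corresponding block are obtained by evaluating $P|_\tau$. A monomial of degree $s$ contributes a matrix with at most $m^s$ distinct rows. By Lemma~\ref{dual}, the block has inner rank at most
$$\sum_{j>2d}\binom{n}{j}m^{n-|J|-j}\le m^{n-|J|}(n/m)^{2d}=n^{-10d}m^{n-|J|}.$$
For each $J$ there are $m^{|J|}$ choices of $\beta$, and there are at most $(2n+1)^d\le n^{2d}$ pairs $(J,\tau)$. Therefore
\begin{equation}\label{upper}
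\irk(H_u)\le n^{-8d}m^n.
\end{equation}
Apply Lemma~\ref{gate} to $v$, where $A_x$ and $B_y$ are the sets of inputs of $v$ that equal $1$ on $E_x$ and on $E^y$, respectively. By (\ref{lower}) and (\ref{upper}), the cost of $v$ is at least $n^{2d}/2>n^d$. This contradiction proves (\ref{claim}).

We now add $X'$ to $X^\circ$, and add to $Y^\circ$ all the sets $Y'_{\alpha,\sigma}$ with $|\alpha|\le d$ that have density less than $\eta$. Then (\ref{invariant}) holds for $v$, with $\beta$ any closed selection contained in $x$.

After the last gate we have $|X^\circ|\le n^dm^{n-d/2}<|\mX|$. Moreover, the density of $Y^\circ$ is at most $n^d(2nm+1)^d\eta$. This is less than $2^{-d}$, because $d<n$ and $n$ is large. At the output node $X_v=\mX$ and $Y_v=\mY$. So (\ref{invariant}) gives a selection $\beta$ with $|\beta|\le d$ such that $y_\beta$ is unsafe for all $y\notin Y^\circ$. Each assignment on the domain of $\beta$ equals $y_\beta$ on a set of density at least $2^{-d}$. Hence all these assignments $\tau$ are unsafe. A functional $L$ for the empty assignment now gives $1=L(1)=\sum_\tau L(\one_\tau)=0$, a contradiction.
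\end{proof}

\begin{remark}
The proof uses that each wire carries a single bit. It does not apply to models in which a whole subspace is passed from one step to the next, such as the monotone polynomial programs of \cite{PS}.
\end{remark}

\section{Constructions}\label{secconstr}

In this section we construct two consistent systems. Both express that a matrix has prescribed row and column sums.

\subsection{Boards and designs}

A \textbf{board} is a rectangular array whose rows and columns are called \textbf{lines}, together with a finite set of \textbf{admissible} fillings for each line. For a set $T$ of lines, $\Sol(T)$ is the set of ways to fill the lines of $T$ admissibly, so that they agree where they cross.

\begin{definition}
A \textbf{design} of order $t$ over a commutative ring $\Lambda$ is a family of functions $\mu_T:\Sol(T)\to\Lambda$, for $|T|\le t$, such that $\mu_\emptyset=1$ and $\mu_T$ is the marginal of $\mu_{T'}$ whenever $T\subseteq T'$. That is, $\mu_T(s)$ is the sum of $\mu_{T'}(s')$ over the extensions $s'$ of $s$. The design is \textbf{centered} at $s\in\Sol(T)$ if $\mu_T$ is the indicator function of $s$.
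\end{definition}

A system $\mE$ \textbf{encodes} the board if the following hold. Each variable belongs to one line, and every admissible filling of that line gives it a value in $\{0,1\}$. Each equation is satisfied by every element of $\Sol(T)$, where $T$ is the set of lines to which its variables belong.

\begin{proposition}\label{encode}
Let $\mE$ encode a board, with at most $d<n$ variables in each equation. Suppose that for all $\Lambda\in\mR$, all $T$ with $|T|\le d$ and all $s\in\Sol(T)$ there is a design of order $3d$ over $\Lambda$ centered at $s$. Then $\mE$ is $d$-consistent over $\mR$.
\end{proposition}

\begin{proof}
Let $\sigma$ have size at most $d$, and let $T$ be the set of lines of its variables. Call $\sigma$ safe if it is induced by some $s\in\Sol(T)$. Then 1) of Definition~\ref{consistent} holds.

Given a safe $\sigma$, take a design centered at such an $s$. For a monomial $w$ of degree at most $3d$ set
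$$L(w)=\sum_{s'\in\Sol(T')}\mu_{T'}(s')\,w(s'),$$
where $T'$ is any set of at most $3d$ lines that includes the lines of the variables of $w$. This does not depend on $T'$. Set $L(w)=0$ for the other monomials. By linearity, the displayed formula holds for every function $w$ of at most $3d$ variables. It gives $L(\one_\sigma)=1$. If $\tau$ is unsafe and $w$ is a monomial of degree at most $2d$, then $\one_\tau w$ vanishes on the corresponding set $\Sol(T')$, so $L(\one_\tau w)=0$.
\end{proof}

\subsection{Pigeonhole boards}

In a \textbf{pigeonhole board} the entries are $0$ or $1$. A row is admissible if it contains exactly one $1$, and a column is admissible if it contains at most one $1$.

The \textbf{chessboard complex} on $r$ rows and $b$ columns is the simplicial complex of the matchings between rows and columns. We use that it is $(r-2)$-connected if $b\ge2r-1$, which is a case of \cite[Theorem 1.1]{BLVZ}. Over fields, results like the next lemma go back to the degree bounds for the pigeonhole principle in \cite{Ra2}.

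\begin{lemma}\label{php}
A pigeonhole board with any number of rows and at least $2t-1$ columns has a design of order $t$ over $\Z$.
\end{lemma}

\begin{proof}
We first treat only rows. For each set $S$ of at most $t$ rows we construct an integer function $\nu_S$ on the matchings that cover exactly the rows in $S$, compatibly with marginals and with $\nu_\emptyset=1$. Let $S=\{i_1<\ldots<i_r\}$, and assume that the proper subsets of $S$ have been treated. Orient the faces of the chessboard complex on $S$ by the order of the rows. By compatibility, $\sum_j(-1)^{j-1}\nu_{S\setminus\{i_j\}}$ is a reduced $(r-2)$-cycle. It is therefore the boundary of an $(r-1)$-chain $\nu_S$. This says exactly that $\nu_S$ has the marginals $\nu_{S\setminus\{i_j\}}$.

Now consider functions on the set of all matchings of the board. For a matching $\pi$, let $e_\pi$ indicate the matchings that contain $\pi$, and write $e_{ij}$ if $\pi$ is the single cell $(i,j)$. The $e_\pi$ are linearly independent, and a product of $r$ functions $e_{ij}$ is either zero or some $e_\pi$ with $|\pi|\le r$. Define a linear functional on the span of the $e_\pi$ with $|\pi|\le t$ by $\nu(e_\pi)=\nu_S(\pi)$, where $S$ is the set of rows of $\pi$. By compatibility,
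\begin{equation}\label{rowsum}
\nu\Big(e_\pi\sum_je_{ij}\Big)=\nu(e_\pi)\quad\mbox{for every row $i$, if $|\pi|<t$.}
\end{equation}
The indicator that a matching induces a given admissible filling on a line is either some $e_{ij}$, or $1-\sum_ie_{ij}$ for an empty column $j$. For $s\in\Sol(T)$, let $\mu_T(s)$ be the value of $\nu$ on the product of these indicators over the lines of $T$. Such a product is zero if the fillings disagree at a crossing. The indicators for a column sum to $1$, and those for the row $i$ sum to $\sum_je_{ij}$. Hence $(\mu_T)$ is a design by (\ref{rowsum}).
\end{proof}

\begin{proposition}\label{systemA}
For every $d\ge3$ there is an explicit system of $O(d^2)$ equations in $n=\Theta(d^2)$ variables, with at most three variables each, that has no nonnegative real solution and is $d$-consistent over the set of all base rings.
\end{proposition}

\begin{proof}
Take the pigeonhole board with $7d+1$ rows and $7d$ columns. Each line gets its own variables $a_1,\ldots,a_r$ for its entries. For a column we include one additional entry, which equals $1$ when the column is empty. Each line also gets variables $s_0,\ldots,s_r$ for the partial sums. The equations are
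$$s_0=0,\qquad s_{j-1}+a_j=s_j\quad(1\le j\le r),\qquad s_r=1,$$
together with the equality of the two variables for each cell. This system encodes the board. In a nonnegative solution, the sum of all cells would be $7d+1$ and also at most $7d$.

Let $|T|\le d$ and $s\in\Sol(T)$. The ones of $s$ form a matching $\pi$. Remove the lines of $T$ and the lines that meet $\pi$, and fill them with ones on $\pi$ and zeros elsewhere. These fillings are admissible and extend $s$. What remains is a pigeonhole board with at least $6d$ columns, which has a design of order $3d$ over $\Z$ by Lemma~\ref{php}. Completing its fillings with the fixed entries gives a design centered at $s$. Now apply Proposition~\ref{encode}.
\end{proof}

\subsection{Boards modulo a power of two}

Let $h=2^\ell$ and $q=2h$. In a \textbf{modular board} the entries lie in $\Z/q\Z$, and a filling of a line is admissible if it has a prescribed sum. We require that the total of the row sums minus the total of the column sums is $h$.

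To obtain designs over $\F_2$ we need the following form of the construction of \cite{BR}. We include a proof. The \textbf{view} of a matching from a set $T$ of vertices records, for each vertex in $T$, its partner or the fact that it is unmatched.

\begin{lemma}\label{matchings}
For every $\ell\ge0$ there are a set $V=V^+\sqcup V^-$ with $|V|=4^\ell$ and $|V^+|-|V^-|=2^\ell$, and an $\F_2$-valued measure $\nu$ of total mass $1$ on the matchings between $V^+$ and $V^-$, with the following property. If $|T|<2^\ell$, then every view from $T$ in which some vertex of $T$ is unmatched has mass $0$.
\end{lemma}

\begin{proof}
For $\ell=0$ take one vertex and the empty matching. Given $V$ and $\nu$ for $\ell$, let $V'=V\times\{0,1,2,3\}$. Put $(w,1),(w,2),(w,3)$ on the side of $w$, and $(w,0)$ on the other side. Then the difference between the sides doubles. We call $\{w\}\times\{0,1,2,3\}$ the fiber of $w$.

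The \emph{blocks} of a matching $\pi$ on $V$ are its edges and its unmatched vertices. Given $\pi$ and a choice of $j\in\{1,2,3\}$ for each block, define a matching on $V'$ as follows. For each vertex $w$ of the block, match $(w,0)$ with $(w,j)$. If the block is an edge $ww'$, also match $(w,i)$ with $(w',i)$ for the two indices $i\notin\{0,j\}$. Give each such choice the mass $\nu(\pi)$. Since the number of choices for each $\pi$ is odd, this defines a measure $\nu'$ of total mass $1$.

Let $T'\subseteq V'$ with $|T'|<2^{\ell+1}$, and fix a view from $T'$ in which a vertex $(w_0,i_0)\in T'$ is unmatched. For a possible block $b$, let $\kappa(b)\in\F_2$ be the number of $j$ that produce this view on the fibers of $b$. We make two observations.
\begin{enumerate}[label={\arabic*)}]
\item If the fibers of $w$ and $w'$ together contain at most one vertex of $T'$, then $\kappa(ww')=\kappa(w)\kappa(w')$. Indeed, if they contain none, both sides are $1$. Suppose that they contain one, in the fiber of $w$, so that $\kappa(w')=1$. If its prescribed partner is in the same fiber, then the same $j$ are counted by $\kappa(ww')$ and $\kappa(w)$. Otherwise each of the two counts is $0$ or $2$.
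\item If the fiber of $w_0$ contains only one vertex of $T'$, then $\kappa(w_0)=0$, since the count is $0$ or $2$.
\end{enumerate}
The view can only arise from matchings $\pi$ that leave $w_0$ unmatched. Its mass is the sum, over these $\pi$, of $\nu(\pi)\prod_b\kappa(b)$, where $b$ runs over the blocks of $\pi$. Write $\kappa(ww')=\kappa(w)\kappa(w')+\delta(ww')$ and expand. The mass becomes
$$\sum_{\pi_0}\ \prod_{ww'\in\pi_0}\delta(ww')\prod_{w\text{ not covered by }\pi_0}\kappa(w)\ \cdot\ \nu\{\pi:\pi_0\subseteq\pi,\ w_0\mbox{ is unmatched in }\pi\},$$
where $\pi_0$ runs over the matchings on $V$ that do not cover $w_0$. Suppose that the two products are nonzero for some $\pi_0$. By 1) and 2), at least two vertices of $T'$ lie over each edge of $\pi_0$, and at least two lie over $w_0$. Hence $|\pi_0|+1\le|T'|/2<2^\ell$. The last factor is the mass of a view from $w_0$ and one endpoint of each edge of $\pi_0$, so it is $0$ by induction.
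\end{proof}

\begin{lemma}\label{modular}
A modular board with at least $h^2$ rows and at least $h^2$ columns has designs of order $h-1$ over $\Z[1/2]$ and over $\F_2$.
\end{lemma}

\begin{proof}
A set of fewer than $h$ lines misses some row and some column. So when such a set is built by adding a line to a set $T$, the new line has a cell outside the lines of $T$, which can be used to adjust its sum. Hence all elements of $\Sol(T)$ have the same number of extensions, and this number is a power of $q$. The uniform distributions on the sets $\Sol(T)$ therefore form a design over $\Z[1/2]$.

For $\F_2$, take $V$ and $\nu$ from Lemma~\ref{matchings}. Identify $V^+$ with a set of rows and $V^-$ with a set of columns. Decrease by $1$ the prescribed sum of each line in $V$. Since $|V^+|-|V^-|=h$, the new row sums and column sums have the same total, so they are realized by some matrix $Z$ over $\Z/q\Z$. For a matching $\pi$, let $Z_\pi$ be the sum of $Z$ and the $0/1$ matrix of $\pi$. A line of $Z_\pi$ is admissible unless it is an unmatched vertex of $V$. The restriction of $Z_\pi$ to a set $T$ of lines is determined by the view of $\pi$ from $T\cap V$. Let $\mu_T$ be the image of $\nu$ under this restriction. The $\mu_T$ are compatible with marginals. For $|T|<h$ they are supported on $\Sol(T)$, by Lemma~\ref{matchings}.
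\end{proof}

\begin{proposition}\label{systemB}
Let $\ell\ge4$ and $d=\lfloor(h-1)/3\rfloor$. There is an explicit system of $O(h^4\ell)$ equations in $n=\Theta(h^4\ell)$ variables, with at most five variables each, such that:
\begin{enumerate}[label={\arabic*)}]
\item some linear combination of the equations reads $0=h$ modulo $q$,
\item the system is $d$-consistent over the set of base rings other than $\Z/2^k\Z$, $k\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the modular board with $b=2h^2$ rows and $b$ columns, in which the first row has sum $h$ and all other lines have sum $0$. Each line gets variables $a_{j,r}$ and $s_{j,r}$, $0\le r\le\ell$, for the binary digits of its $j$-th entry and of its $j$-th partial sum modulo $q$. It also gets variables $c_{j,r}$, $0\le r\le\ell+1$, for the carries of the $j$-th addition. The equations are
\begin{equation}\label{adder}
c_{j,0}=0,\qquad s_{j-1,r}+a_{j,r}+c_{j,r}=s_{j,r}+2c_{j,r+1}\qquad(1\le j\le b,\ 0\le r\le\ell).
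\end{equation}
We add equations that set the $s_{0,r}$ to $0$ and the $s_{b,r}$ to the digits of the prescribed sum. For each cell we also equate the digits of its row copy and its column copy. This system encodes the board.

Multiply the second equation in (\ref{adder}) by $2^r$ and sum over $r$ and $j$. Modulo $q$ the carries cancel, and we find that $\sum_{j,r}2^ra_{j,r}$ equals the prescribed sum of the line. Summing over the rows and subtracting the columns gives 1).

Let $|T|\le d$ and $s\in\Sol(T)$. Remove the lines of $T$, and subtract the entries of $s$ from the prescribed sums of the other lines. As the removed lines have the correct sums, the result is again a modular board. It has at least $h^2$ rows and columns. By Lemma~\ref{modular} it has designs of order $3d$ over $\Z[1/2]$ and over $\F_2$. Completing their fillings with $s$ gives designs centered at $s$. Each base ring in 2) is either $\F_2$ or a $\Z[1/2]$-algebra, so Proposition~\ref{encode} applies.
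\end{proof}

\section{Lower bounds and secret sharing}\label{secsep}

We now combine Theorem~\ref{lifting} with the two constructions. The first gives a function that is hard over all rings at once.

\begin{theorem}\label{allrings}
For infinitely many $N$ there is an explicit list of $N$ linear equations, with at most three variables each, such that the following holds. Let $f$ be the monotone function that accepts a subset of the list if and only if the subset has no nonnegative real solution. Then $f$ is computable in polynomial time, and every span circuit for $f$ has size $2^{\Omega(N^{1/38})}$.
\end{theorem}

\begin{proof}
Let $\mE$ be the system of Proposition~\ref{systemA}, and take the list $\mE^*$. Then $N=O(nm^3)=O(n^{19})=O(d^{38})$. The function $f$ can be evaluated by linear programming. It accepts every $E_x$ and rejects every $E^y$. By Remark~\ref{local} and Theorem~\ref{lifting}, every span circuit for $f$ has size greater than $n^d$, for large $d$.
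\end{proof}

The second construction separates the rings $\Z/2^k\Z$ from all fields.

\begin{theorem}\label{separation}
For infinitely many $N$ there is an explicit access structure $\Gamma$ on $N$ parties such that:
\begin{enumerate}[label={\arabic*)}]
\item $\Gamma$ has a perfect abelian scheme with a one-bit secret, in which each share is one element of $\Z/2^k\Z$, where $k=O(\log N)$,
\item a span circuit for $\Gamma$ has size $2^{\Omega(N^{1/125})}$ if none of its rings has an element of additive order $4$. In particular, this holds if each gate is over a field.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mE$ be the system of Proposition~\ref{systemB}, and let $k=\ell+1$. The parties are the elements of $\mE^*$, so that $h\le N=O(nm^5)=O(n^{31})=O(h^{125})$. Write the equation of party $i$ as $a_i\cdot y=b_i$. A set $A$ belongs to $\Gamma$ if some linear combination of its equations reads $0=h$ modulo $q$.

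The dealer picks a uniform element $(u,t)\in(\Z/q\Z)^{nm}\times\Z/q\Z$. The secret is $t$ modulo $2$, and party $i$ receives $a_i\cdot u-b_it$. In the notation of Examples~\ref{exgates}, the module $M_i$ is generated by $(a_i,-b_i)$ and $M_0$ is generated by $(0,h)$. Thus $A\in\Gamma$ if and only if $M_0\subseteq M_A$. Since $M_0$ has length one, $M_0\cap M_A=0$ for all other sets $A$. This proves 1).

Every $E_x$ belongs to $\Gamma$ by Proposition~\ref{systemB}. No $E^y$ does, because $E^y$ has a solution and $h\neq0$ in $\Z/q\Z$. Under the hypothesis of 2), no gate has base ring $\Z/2^j\Z$ with $j\ge2$. So Theorem~\ref{lifting} gives size greater than $n^d$ for large $\ell$, where $d=\Omega(h)$.
\end{proof}

By a \textbf{composition} of linear schemes we mean a scheme built as follows. The secret is shared with a span program over a finite field. Each field element so produced is either given to a party, or is encoded and shared again in the same way, possibly over another field.

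\begin{corollary}\label{sharing}
The access structure $\Gamma$ of Theorem~\ref{separation} has an abelian scheme of total information ratio $O(N\log N)$. On the other hand:
\begin{enumerate}[label={\arabic*)}]
\item every mixed-linear scheme for $\Gamma$ has total information ratio $2^{\Omega(N^{1/125})}$, and so does every abelian scheme whose group has no element of order $4$,
\item every composition of linear schemes that realizes $\Gamma$ hands out $2^{\Omega(N^{1/125})}$ field elements.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bound is part 1) of Theorem~\ref{separation}. By Examples~\ref{exgates} and Remark~\ref{local}, a scheme as in 1) yields a single span gate for $\Gamma$, over $\F_2$ or over $\Z/p^j\Z$ with $p$ odd, whose cost is at most the total information ratio.

A composition yields a span circuit for $\Gamma$ over fields. This circuit is a tree with one wire for each row of each span program, so its size is at most the number of wires. After deleting the gates that are constant or have a single row, there are at most twice as many wires as leaves. The number of leaves is at most the number of field elements handed out. In both cases the bound follows from part 2) of Theorem~\ref{separation}.
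\end{proof}

\end{document}
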